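\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[title]{appendix}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\bW}{\mathbf W}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{mod}}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{The Optimal Modulus of Continuity of Approximate Geodesics and Barycenters in Wasserstein Space}
\author{Claude}
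\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how stably one can interpolate between arbitrary probability measures on a convex body in $\R^d$, $d\ge3$, along curves of nearly minimal $W_2$-length. For every $L>1$ there is an interpolation rule whose curves are at most $L$ times longer than geodesics and whose modulus of continuity in the endpoints is $O(r\sqrt{\log(1/r)})$. No rule, whatever the value of $L$, has a modulus of smaller order. In particular, the Wasserstein space has no Lipschitz bicombing. The same modulus is optimal for approximate barycenters with any approximation ratio strictly between $1$ and $2$, whereas ratio $2$ allows Lipschitz dependence. The construction uses a minimax entropic regularization and makes no regularity assumption on the measures. The lower bound uses expander graphs.
\end{abstract}

\setcounter{tocdepth}{1}
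\tableofcontents

\section{Introduction}

Displacement interpolation~\cite{McC97} and Wasserstein barycenters~\cite{AC11} average probability measures by moving mass. On the real line both operations are Lipschitz in their data. In dimension $d\geq2$ neither can be selected continuously, as one sees already for pairs of two-point measures~\cite[Section~1.2]{CDM24}.

Let $\Omega\subset\R^d$ be a compact convex set with nonempty interior, normalized to have diameter $1$. We equip $\cP(\Omega)$ with the quadratic Wasserstein distance $W_2$. For $p=1,2$ we write $\bW_p$ for the $p$-Wasserstein distance on $\cP(\cP(\Omega))$ with ground metric $W_2$. For $\PP\in\cP(\cP(\Omega))$ put
\[
\Var_\PP(\mu):=\int W_2^2(\mu,\rho)\,\dd\PP(\rho),\qquad
V(\PP):=\min_{\mu\in\cP(\Omega)}\Var_\PP(\mu)^{1/2}.
\]
The minimizers are the barycenters of $\PP$. Since $V(\PP)$ is the $\bW_2$-distance from $\PP$ to the set of Dirac masses, $V$ is $1$-Lipschitz.

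There are two established remedies for the discontinuity. One restricts the data to measures with controlled densities and supports, and obtains H\"older estimates~\cite{DM23,CDM24,For26,WW26}. The other adds an entropy to the problem~\cite{BCP19,CEK21,EN22,Chi23}. This introduces an additive error, and the stability constants blow up at least polynomially as the regularization is removed. Neither remedy answers the following question. \emph{If a constant factor of optimality is given up, can one interpolate between all pairs of measures in a Lipschitz way? If not, what is the best modulus of continuity?}

In metric terms, the question asks for a Lipschitz bicombing, a weak substitute for non-positive curvature~\cite{DL15,Bas24}. For $W_1$, linear interpolation provides one. The space $(\cP(\Omega),W_2)$ has no upper curvature bound when $d\ge2$, which is the reason why classical Lipschitz extension theorems do not apply to it~\cite{Lav19}. Curvature alone does not decide the question, because the existence of a Lipschitz bicombing is invariant under bi-Lipschitz changes of metric. We know of no earlier answer.

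The construction has to overcome two losses. First, an entropic penalty that respects the relative error must be weighted by the transport cost, and it gives strong convexity only of order $1/\Lambda$, where $\Lambda$ is the logarithm of the inverse scale. A direct perturbation argument then loses a factor $\Lambda$. We reduce this to $\sqrt\Lambda$ by letting an adversary displace the particles. Second, strong convexity controls a Hellinger distance, which in general bounds $W_2$ only with exponent $1/2$. We recover exponent $1$ by spreading a small part of the mass along the transport paths. The lower bound shows that some mass must always be spread, and that its location cannot be chosen stably.

\paragraph{Contributions.}
\begin{enumerate}[{\rm(i)}]
\item We construct nearly geodesic interpolations and nearly optimal barycenters, for arbitrary measures, that are Lipschitz up to a factor $\sqrt{\log}$.
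\item We prove that for $d\geq3$ this factor is necessary for every rule.
\item We show that, for $d\ge3$, the smallest approximation ratio of a Lipschitz barycenter map is exactly $2$.
\item We deduce non-retraction results for Wasserstein spaces, and a sampling bound without regularity assumptions.
\end{enumerate}

\subsection{Main results}

Let $L\geq1$. An \emph{$L$-bicombing} assigns to each pair $\mu,\nu\in\cP(\Omega)$ a curve $(\sigma_t(\mu,\nu))_{t\in[0,1]}$ in $\cP(\Omega)$ from $\mu$ to $\nu$, such that
\[
W_2\bigl(\sigma_s(\mu,\nu),\sigma_t(\mu,\nu)\bigr)\le L|s-t|\,W_2(\mu,\nu).
\]
Its modulus $\osc_\sigma(r)$ is the supremum of $W_2(\sigma_t(\mu,\nu),\sigma_t(\mu',\nu'))$ over all $t$ and all data with $W_2(\mu,\mu')\le r$ and $W_2(\nu,\nu')\le r$. We use the increasing function
\[
\omega(r):=r\sqrt{\log(e/r)},\qquad 0<r\le1 .
\]

\begin{theorem}\label{thm:geo}
\begin{enumerate}[{\rm(i)}]
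\item For every $d\geq1$ and $L>1$ there is an $L$-bicombing such that, with $r=\max\{W_2(\mu,\mu'),W_2(\nu,\nu')\}>0$,
\[
W_2\bigl(\sigma_t(\mu,\nu),\sigma_t(\mu',\nu')\bigr)\le C_L\,r\sqrt{d\log\frac{e}{\max\{r,W_2(\mu,\nu)\}}}.
\]
The constant $C_L$ depends only on $L$. In particular, $\osc_\sigma\le C_L\sqrt d\,\omega$.
\item If $d\geq3$ and $L\geq1$, every $L$-bicombing satisfies $\osc_\sigma(r)\geq cL^{-1}\omega(r)$ for $0<r<r_0(L,\Omega)$, with a universal $c>0$.
\end{enumerate}
\end{theorem}

A map $b:\cP(\cP(\Omega))\to\cP(\Omega)$ is an \emph{$\alpha$-barycenter map} if
\[
\Var_\PP(b(\PP))\le\alpha V(\PP)^2\qquad\text{for every }\PP.
\]
Its modulus $\osc_b(r)$ is the supremum of $W_2(b(\PP),b(\PP'))$ over $\bW_2(\PP,\PP')\le r$.

\begin{theorem}\label{thm:bar}
\begin{enumerate}[{\rm(i)}]
\item For every $d\geq1$ and $\alpha>1$ there is an $\alpha$-barycenter map such that, with $r=\bW_2(\PP,\PP')>0$,
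\[
W_2\bigl(b(\PP),b(\PP')\bigr)\le C_\alpha\,r\sqrt{d\log\frac e{\max\{r,V(\PP)\}}}.
\]
The constant $C_\alpha$ depends only on $\alpha$. In particular, $\osc_b\le C_\alpha\sqrt d\,\omega$.
\item If $d\geq3$ and $1\le\alpha<2$, every $\alpha$-barycenter map satisfies $\osc_b(r)\geq c(2-\alpha)\,\omega(r)$ for $0<r<r_0(\alpha,\Omega)$, with a universal $c>0$. This already holds on laws of the form $\frac12(\delta_\mu+\delta_\nu)$.
\end{enumerate}
\end{theorem}

\begin{remark}[The two endpoint ratios]\label{rem:two}
No $1$-barycenter map is continuous when $d\ge2$, by the example cited above. On the other hand, the mixture $\PP\mapsto\int\rho\,\dd\PP(\rho)$ is $1$-Lipschitz for $\bW_2$, by convexity of $W_2^2$, and it is a $2$-barycenter map. The latter is the known Lang--Schroeder--Sturm inequality (see~\cite{ANN18}), and we recall the argument.

Let $Z$ be distributed according to a barycenter. Draw $\rho,\rho'$ from $\PP$, independently of each other and of $Z$. Couple $X\sim\rho$ and $X'\sim\rho'$ optimally with $Z$, so that $X,X'$ are conditionally independent and identically distributed given $Z$. The variance of the mixture is at most
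\[
\E W_2^2(\rho,\rho')\le\E|X-X'|^2\le2\,\E|X-Z|^2=2V(\PP)^2 .
\]
Thus for $d\geq3$ there are three regimes: discontinuity at $\alpha=1$, modulus $\omega$ for $1<\alpha<2$, and Lipschitz continuity for $\alpha\geq2$.
\end{remark}

\subsection{Consequences and comparison with earlier work}

Section~\ref{sec:app} shows that, for $d\ge3$, $(\cP(\Omega),W_2)$ is not a Lipschitz retract of a normed space or of a $\mathrm{CAT}(0)$ space. On the whole of $\cP_2(\R^d)$, the modulus of every $L$-bicombing is infinite at every scale. We also show that the map of Theorem~\ref{thm:bar} can be estimated from samples at the usual empirical $W_2$ rate, up to a logarithm.

Carlier, Delalande and M\'erigot~\cite{CDM24} prove $\frac16$-H\"older stability of exact barycenters with respect to $\bW_1$, when a positive fraction of the measures is regular. Theorem~\ref{thm:bar} concerns approximate barycenters and the larger distance $\bW_2$, so it does not contain their result. In exchange, it has no hypothesis on the measures and is Lipschitz up to a sharp logarithmic factor. The regularized barycenters of~\cite{BCP19,CEK21,Chi23} need a parameter that tends to zero with $V(\PP)$ in order to keep a fixed approximation ratio. The available stability constants are then at least polynomial in $1/V(\PP)$, where ours is $\sqrt{\log(e/V(\PP))}$. Bogachev and Popova~\cite{BP21} select $\eps$-optimal plans continuously, without a modulus. Trade-offs between approximation and Lipschitz continuity for graph algorithms are studied in~\cite{KY23}.

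Several tools are borrowed. The adversarial displacement is a sup-convolution in the manner of Lasry and Lions~\cite{LL86}. Lemma~\ref{lem:neg} is a variant of Peyre's comparison between $W_2$ and a negative Sobolev norm~\cite{Pey18}. The use of dense chains of atoms to encode a graph in $\cP_2(\R^3)$ is due to Andoni, Naor and Neiman~\cite{ANN18}, who used it to rule out embeddings into Banach spaces of nontrivial type. The expander inequality is used as in~\cite{LLR95}. The new step in the lower bound is to control the intermediate measures, which are arbitrary and need not lie on the encoded graph.

\paragraph{Open problems.}
The upper bounds hold in the plane, but our lower bound does not, and we do not know whether a Lipschitz bicombing exists for $d=2$. We also do not determine the best modulus of approximate barycenters with respect to $\bW_1$, or the best dependence of the constants on $d$, $L$ and $\alpha$.

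\paragraph{Organization.}
Section~\ref{sec:upper} proves the upper bounds and Section~\ref{sec:lower} the lower bounds. Section~\ref{sec:app} contains the applications. Two auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Stable Selections}\label{sec:upper}

Throughout this section $\eta\in(0,1/16]$ is fixed. The letter $C$ denotes a universal constant and $C_\eta$ a constant depending only on $\eta$. We write $\|\cdot\|$ for the $L^2$ norm of a random vector.

\subsection{Minimax regularization}

A \emph{presentation} of $\PP$ is a pair of random variables $(I,X)$ such that the conditional law $\rho_I$ of $X$ given $I$ is a random element of $\cP(\Omega)$ with law $\PP$. The \emph{canonical} presentation is the space $\cP(\Omega)\times\Omega$ with measure $\PP(\dd\rho)\rho(\dd x)$, where $I=\rho$ and $X=x$.

Optimal plans can be selected measurably~\cite[Corollary~5.22]{Vil09}. Hence any two laws $\PP,\PP'$ have presentations $(I,X)$ and $(I,X')$, with the same $I$, such that $\|X-X'\|=\bW_2(\PP,\PP')$. For any presentations with the same $I$ one has $\|X-X'\|\geq\bW_2(\PP,\PP')$.

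Fix $\eps\in(0,1/2]$ and an $\eps$-net $G\subset\Omega$ with $|G|\le(3/\eps)^d$. Set
\[
p_{\min}:=\frac{\eps^2}{|G|},\qquad
\Lambda:=\log\frac1{p_{\min}}\le(d+2)\log\frac3\eps,\qquad
f(s):=s+\frac\eta\Lambda s\log s .
\]
Then $f$ is convex, and
\begin{equation}\label{eq:f}
(1-\eta)s\le f(s)\le s\qquad(p_{\min}\le s\le1).
\end{equation}
A random vector $p=(p_z)_{z\in G}$ is \emph{admissible} if $p_z\geq p_{\min}$, $\sum_zp_z=1$, and each $\E[p_z\mid I]$ is almost surely constant. Such a vector describes transport plans from all the measures $\rho_I$ to one common measure on $G$. For an $\Omega$-valued random variable $Y$ and an admissible $p$, put
\begin{equation}\label{eq:L}
\cL(Y,p):=\E\Bigl[\sum_{z\in G}|Y-z|^2f(p_z)-K|Y-X|^2\Bigr],\qquad K:=1+\frac1\eta .
\end{equation}
This functional is convex in $p$. Since $\sum_zf(p_z)\le1$, the map $Y\mapsto\cL(Y,p)+\eta^{-1}\|Y\|^2$ is concave. A pair $(Y,p)$ is a \emph{saddle point} if
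\[
\cL(\hat Y,p)\le\cL(Y,p)\le\cL(Y,\hat p)
\]
for all $\Omega$-valued $\hat Y$ and all admissible $\hat p$.

\begin{lemma}\label{lem:saddle}
For every $\PP$ there are Borel functions $Y_\PP,p_\PP$ on $\cP(\Omega)\times\Omega$ such that $Y=Y_\PP(\rho_I,X)$ and $p=p_\PP(\rho_I,X)$ form a saddle point in every presentation of $\PP$.
\end{lemma}

The proof is in Appendix~\ref{app}. We fix such functions once and for all, and $(Y,p)$ always denotes this saddle point. The quantities
\[
A^2:=\E\sum_z|Y-z|^2p_z,\qquad B^2:=\E\sum_z|X-z|^2p_z,\qquad U:=\|Y-X\|
\]
do not depend on the presentation.

\begin{lemma}\label{lem:cost}
With $V=V(\PP)$,
\[
B\le(1+2\eta)(V+2\eps),\qquad U\le2\eta B,\qquad A\le(1+2\eta)B .
\]
\end{lemma}

\begin{proof}
Choose a presentation that carries a variable $Z$ such that, given $I$, the pair $(X,Z)$ is an optimal coupling of $\rho_I$ with a fixed barycenter. Let $(C_z)_{z\in G}$ be a Borel partition of $\Omega$ with $C_z\subset\overline B(z,\eps)$. The vector $\hat p_z=(1-\eps^2)\mathbf 1_{\{Z\in C_z\}}+p_{\min}$ is admissible, and
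\[
\E\sum_z|X-z|^2\hat p_z\le(V+\eps)^2+\eps^2\le(V+2\eps)^2 .
\]
By \eqref{eq:f}, the saddle inequalities and the triangle inequality,
\[
(1-\eta)B^2\le\cL(X,p)\le\cL(Y,\hat p)\le(V+2\eps+U)^2-KU^2\le(1+\eta)(V+2\eps)^2 .
\]
This gives the first bound. Next, the inequality $\cL(X,p)\le\cL(Y,p)$ gives
\[
KU^2\le\E\sum_z\bigl(|Y-z|^2-|X-z|^2\bigr)f(p_z)\le U^2+2UB,
\]
so $U\le2\eta B$. Finally $A\le B+U$.
\end{proof}

\subsection{Stability of the saddle point}

\begin{proposition}\label{prop:mono}
Let $(I,X)$ and $(I,X')$ present $\PP$ and $\PP'$. Let $(Y,p)$ and $(Y',p')$ be the corresponding saddle points, for the same $\eps$ and $G$, and put $\Delta=\|X-X'\|$. Then
\[
\|Y-Y'\|\le(1+\eta)\Delta,\qquad
H^2:=\E\sum_z|Y-z|^2\Bigl(\sqrt{p_z}-\sqrt{p'_z}\Bigr)^2\le\frac{\Lambda}{\eta^2}\,\Delta^2 .
\]
\end{proposition}

\begin{proof}
Let $\cL'$ be the functional \eqref{eq:L} with $X'$ in place of $X$. The two problems have the same admissible sets. For $s,s'\in[p_{\min},1]$,
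\[
f(s')-f(s)-f'(s)(s'-s)=\frac\eta\Lambda\Bigl(s'\log\frac{s'}s-s'+s\Bigr)\geq\frac\eta\Lambda\bigl(\sqrt{s'}-\sqrt s\bigr)^2 .
\]
Since $p$ minimizes $\cL(Y,\cdot)$ over a convex set, the directional derivative towards $p'$ is nonnegative. Therefore
\[
\cL(Y,p')\geq\cL(Y,p)+\frac\eta\Lambda H^2 .
\]
Strong concavity in the first variable gives, in the same way,
\[
\cL(Y,p)\geq\cL(Y',p)+\eta^{-1}\|Y-Y'\|^2 .
\]
For the primed problem we keep only
\[
\cL'(Y',p)\geq\cL'(Y',p')\geq\cL'(Y,p')+\eta^{-1}\|Y-Y'\|^2 .
\]
Add these inequalities. As $\cL-\cL'$ does not depend on the second variable, all terms containing $f$ cancel:
\begin{align*}
\frac\eta\Lambda H^2+\frac2\eta\|Y-Y'\|^2
&\le(\cL-\cL')(Y,p')-(\cL-\cL')(Y',p)\\
&=2K\,\E\langle Y-Y',X-X'\rangle\le2K\|Y-Y'\|\Delta .
\end{align*}
Hence $\|Y-Y'\|\le\eta K\Delta=(1+\eta)\Delta$. Maximizing $2Ky\Delta-2y^2/\eta$ over $y$ gives
\[
\frac\eta\Lambda H^2\le\frac{\eta K^2}2\Delta^2\le\frac{\Delta^2}\eta .\qedhere
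\]
\end{proof}

\subsection{Gluing the scales}

To obtain a multiplicative error, $\eps$ must be comparable to $\eta V(\PP)$. For $j\geq1$ put $\eps_j=\eta2^{-j}$ and fix a net $G_j$ as above. An index $j$ marks the objects of the previous subsections at this scale. For $V\in(0,1]$ define
\[
\chi_j(V):=\cos\Bigl(\frac\pi2\min\bigl\{|\log_2(1/V)+1-j|,\,1\bigr\}\Bigr).
\]
At most two of these numbers are nonzero, and $\sum_j\chi_j^2=1$. Moreover,
\begin{gather}
\chi_j(V)\neq0\ \Longrightarrow\ \eta V/4<\eps_j<\eta V,\label{eq:scale}\\
\sum_j\bigl(\chi_j(V)-\chi_j(V')\bigr)^2\le C\,\frac{|V-V'|^2}{V^2}\qquad\text{if }|V-V'|\le V/2.\label{eq:chi}
\end{gather}
The last bound holds because $(\chi_j)_j$ moves in $\ell^2$ with speed $\pi/2$ as a function of $\log_2V$.

Assume $V=V(\PP)>0$. For $z\in G_j$, let $\gamma_{j,z}:[0,1]\to\Omega$ be the random path that is affine on $[0,\sqrt\eta]$ and on $[\sqrt\eta,1]$, with
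\[
\gamma_{j,z}(0)=X,\qquad\gamma_{j,z}(\sqrt\eta)=Y^j,\qquad\gamma_{j,z}(1)=z .
\]
Give this path the weight $q_{j,z}:=\chi_j(V)^2p^j_z$. The weights sum to $1$. Let $E\in\sigma(I)$ be an event of probability at least $1/2$, and write $\E_E$ for conditional expectation given $E$. Thus $\E_E\le2\E$ on nonnegative variables. Define a curve in $\cP(\Omega)$ by
\begin{equation}\label{eq:m}
m^E_\tau:=\E_E\sum_{j,z}q_{j,z}\,\delta_{\gamma_{j,z}(\tau)},\qquad\tau\in[0,1].
\end{equation}
It starts at the law of $X$ given $E$. By admissibility, its endpoint $m_1$ does not depend on $E$. When $E$ is the whole space we write $m_\tau$.

\begin{lemma}\label{lem:speed}
One has $\Var_\PP(m_1)^{1/2}\le(1+C\eta)V$. The curve $m^E$ is $(1+C\sqrt\eta)V$-Lipschitz in each of the following cases:
\begin{enumerate}[{\rm(a)}]
\item $E$ is the whole space;
\item $I$ is uniform on $\{0,1\}$ and $E=\{I=i\}$.
\end{enumerate}
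\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cost} and \eqref{eq:scale}, every $j$ with $\chi_j(V)\ne0$ satisfies
\[
A_j,\,B_j\le(1+C\eta)V,\qquad U_j\le C\eta V .
\]
Given $I$, the weights $q$ define a coupling of $\rho_I$ and $m_1$. Hence $\Var_\PP(m_1)\le\sum_j\chi_j^2B_j^2$, which proves the first claim.

The speed of $m^E$ is at most $(\E_E\sum q_{j,z}|\dot\gamma_{j,z}|^2)^{1/2}$. On $[0,\sqrt\eta]$ this is at most $C\sqrt\eta\,V$. On $[\sqrt\eta,1]$ it is at most
\[
\frac1{1-\sqrt\eta}\max_j\bigl(B_{j,E}+\sqrt2\,U_j\bigr),\qquad B_{j,E}^2:=\E_E\sum_z|X-z|^2p^j_z,
\]
where the maximum is over $\chi_j(V)\neq0$. In case (a), $B_{j,E}=B_j$ and we are done.

In case (b), let $B_{j,0}$ and $B_{j,1}$ be the two values of $B_{j,E}$. Both $\rho_0$ and $\rho_1$ are coupled to the same measure on $G_j$, so $B_{j,0}+B_{j,1}\geq W_2(\rho_0,\rho_1)=2V$. Also $B_{j,0}^2+B_{j,1}^2=2B_j^2$. It follows that $(B_{j,0}-B_{j,1})^2\le4(B_j^2-V^2)$, and so
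\[
B_{j,i}\le B_j+\sqrt{B_j^2-V^2}\le(1+C\sqrt\eta)V .\qedhere
\]
\end{proof}

We call two Lipschitz curves $c,\tilde c:[0,1]\to\cP(\Omega)$ \emph{$h$-linked} if, for every $\varphi\in C_c^\infty(\R^d)$ and almost every $\tau$,
\[
\Bigl|\frac{\dd}{\dd\tau}\int\varphi\,\dd(c_\tau-\tilde c_\tau)\Bigr|\le h\Bigl(\int|\nabla\varphi|^2\,\dd(c_\tau+\tilde c_\tau)\Bigr)^{1/2}.
\]

\begin{proposition}\label{prop:link}
Let $(I,X)$ and $(I,X')$ present $\PP$ and $\PP'$. Assume that $V=V(\PP)>0$ and $\Delta=\|X-X'\|\le V/2$. Let $m^E$ and $m'^E$ be the curves \eqref{eq:m} of the two presentations. There is a Lipschitz curve $\tilde m^E$ with $\tilde m^E_0=m^E_0$ and $\tilde m^E_1=m'_1$ such that:
\begin{enumerate}[{\rm(a)}]
\item $W_2(\tilde m^E_\tau,m'^E_\tau)\le3\Delta$ for every $\tau$;
\item $m^E$ and $\tilde m^E$ are $h$-linked, with $h=C_\eta\Delta\sqrt{d\log(e/V)}$.
\end{enumerate}
\end{proposition}

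\begin{proof}
Primes mark the objects attached to $\PP'$. Since $|V-V'|\le\Delta\le V/2$, they are well defined. We combine the unprimed paths with the primed weights:
\[
\tilde m^E_\tau:=\E_E\sum_{j,z}q'_{j,z}\,\delta_{\gamma_{j,z}(\tau)} .
\]
The claims about the endpoints are immediate. Moreover,
\[
|\gamma_{j,z}(\tau)-\gamma'_{j,z}(\tau)|^2\le|X-X'|^2+|Y^j-Y'^j|^2 ,
\]
and the right side does not depend on $z$. Proposition~\ref{prop:mono} therefore gives (a).

For (b), only indices $j$ with $\chi_j\ne0$ or $\chi_j'\neq0$ occur. For these, $\eta V/8<\eps_j<2\eta V$ by \eqref{eq:scale}. Hence
\begin{equation}\label{eq:active}
A_j\le CV,\qquad U_j\le C\eta V,\qquad\Lambda_j\le C_\eta\,d\log(e/V).
\end{equation}
For $\tau\neq\sqrt\eta$,
\begin{equation}\label{eq:flux}
\frac{\dd}{\dd\tau}\int\varphi\,\dd(m^E_\tau-\tilde m^E_\tau)=\E_E\sum_{j,z}(q_{j,z}-q'_{j,z})\,\bigl\langle\nabla\varphi(\gamma_{j,z}),\dot\gamma_{j,z}\bigr\rangle .
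\end{equation}
We apply the Cauchy--Schwarz inequality together with
\[
|s-s'|\le\sqrt{2(s+s')}\,\bigl|\sqrt s-\sqrt{s'}\bigr| .
\]

If $\tau<\sqrt\eta$, the path does not depend on $z$. We first sum over $z$ in \eqref{eq:flux}, which replaces $q_{j,z}-q'_{j,z}$ by $\chi_j^2-\chi_j'^2$. The required inequality then holds with the constant $h_1$ given by
\[
h_1^2=\frac4\eta\sum_j(\chi_j-\chi_j')^2U_j^2\le C\Delta^2 ,
\]
where we used \eqref{eq:chi} and \eqref{eq:active}.

If $\tau>\sqrt\eta$, it holds with
\[
h_2^2=\frac4{(1-\sqrt\eta)^2}\,\E\sum_{j,z}\Bigl(\sqrt{q_{j,z}}-\sqrt{q'_{j,z}}\Bigr)^2|Y^j-z|^2 .
\]
Write
\[
\sqrt{q_{j,z}}-\sqrt{q'_{j,z}}=(\chi_j-\chi'_j)\sqrt{p^j_z}+\chi_j'\Bigl(\sqrt{p^j_z}-\sqrt{p'^j_z}\Bigr).
\]
By \eqref{eq:chi}, \eqref{eq:active} and Proposition~\ref{prop:mono},
\[
h_2^2\le C\sum_j(\chi_j-\chi_j')^2A_j^2+C\sum_j\chi_j'^2H_j^2\le C_\eta\,\Delta^2\,d\log(e/V).\qedhere
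\]
\end{proof}

\subsection{Averaging along curves}

For a curve $c$ and a probability measure $\zeta$ on $[0,1]$, write $c[\zeta]:=\int c_\tau\,\zeta(\dd\tau)$. Convexity of $W_2^2$ gives
\begin{equation}\label{eq:avg}
W_2(c[\zeta],c[\zeta'])\le\operatorname{Lip}(c)\,W_2(\zeta,\zeta'),\qquad
W_2(c[\zeta],\tilde c[\zeta])\le\sup_\tau W_2(c_\tau,\tilde c_\tau).
\end{equation}
The next lemma is also proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:neg}
Let $\rho,\tilde\rho\in\cP(\Omega)$. Suppose that
\[
\Bigl|\int\varphi\,\dd(\rho-\tilde\rho)\Bigr|\le h\Bigl(\int|\nabla\varphi|^2\,\dd(\rho+\tilde\rho)\Bigr)^{1/2}\qquad\text{for all }\varphi\in C_c^\infty(\R^d).
\]
Then $W_2(\rho,\tilde\rho)\le2\sqrt2\,h$.
\end{lemma}

\begin{lemma}\label{lem:smear}
Let $c,\tilde c$ be $h$-linked, and let $J\subset[0,1]$ be a closed interval such that $c$ and $\tilde c$ agree at one endpoint of $J$. Suppose that $\zeta$ is concentrated on $J$ and dominates $\eta$ times Lebesgue measure on $J$. Then
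\[
W_2(c[\zeta],\tilde c[\zeta])\le2\sqrt2\,h/\sqrt\eta .
\]
\end{lemma}

\begin{proof}
The function $F(\tau)=\int\varphi\,\dd(c_\tau-\tilde c_\tau)$ is Lipschitz and vanishes at an endpoint of $J$. Therefore
\begin{align*}
\Bigl|\int F\,\dd\zeta\Bigr|\le\int_J|F'|\,\dd\tau
&\le h\Bigl(\int_J\int|\nabla\varphi|^2\,\dd(c_\tau+\tilde c_\tau)\,\dd\tau\Bigr)^{1/2}\\
&\le\frac h{\sqrt\eta}\Bigl(\int|\nabla\varphi|^2\,\dd\bigl(c[\zeta]+\tilde c[\zeta]\bigr)\Bigr)^{1/2}.
\end{align*}
Lemma~\ref{lem:neg} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bar}(i)]
If $V(\PP)=0$, then $\PP=\delta_\rho$ and we set $b(\PP)=\rho$. Otherwise set
\[
b(\PP):=m[\zeta],\qquad\zeta:=(1-\eta)\delta_1+\eta\,\mathrm{Leb}_{[0,1]} .
\]
This does not depend on the presentation. Since $W_2(\zeta,\delta_1)\le\sqrt\eta$, Lemma~\ref{lem:speed} and \eqref{eq:avg} give
\[
\Var_\PP(b(\PP))^{1/2}\le(1+C\sqrt\eta)V(\PP).
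\]
Choose $\eta$ so that $(1+C\sqrt\eta)^2\le\min\{\alpha,4\}$.

Take presentations with $\Delta=r=\bW_2(\PP,\PP')$. If $r\le V/2$, then Proposition~\ref{prop:link}, Lemma~\ref{lem:smear} and \eqref{eq:avg} give
\[
W_2(b(\PP),b(\PP'))\le W_2(m[\zeta],\tilde m[\zeta])+W_2(\tilde m[\zeta],m'[\zeta])\le C_\eta\,r\sqrt{d\log(e/V)} .
\]
If $r>V/2$, then $V'\le V+r<3r$. The triangle inequality for $\bW_2$ now gives
\[
W_2(b(\PP),b(\PP'))\le2V+r+2V'\le11r .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geo}(i)]
Set $\sigma_t(\mu,\mu)=\mu$. For $\mu\neq\nu$, let $\PP=\frac12(\delta_\mu+\delta_\nu)$, so that $V=\frac12W_2(\mu,\nu)$. Present $\PP$ with $I$ uniform on $\{0,1\}$, $\rho_0=\mu$ and $\rho_1=\nu$. Define
\begin{equation}\label{eq:c}
c_\tau:=\begin{cases}m^{\{I=0\}}_{2\tau},&0\le\tau\le1/2,\\[2pt] m^{\{I=1\}}_{2-2\tau},&1/2\le\tau\le1.\end{cases}
\end{equation}
The two halves meet at $m_1$. The curve $c$ depends only on $(\mu,\nu)$ and joins $\mu$ to $\nu$. By Lemma~\ref{lem:speed}, it is $(1+C\sqrt\eta)W_2(\mu,\nu)$-Lipschitz.

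Let $J_t=[0,2t]$ for $t\le1/2$ and $J_t=[2t-1,1]$ for $t\geq1/2$. Put
\[
\zeta_t:=(1-\eta)\delta_t+\eta\,\mathrm{Unif}(J_t),\qquad\sigma_t(\mu,\nu):=c[\zeta_t].
\]
Then $\zeta_0=\delta_0$ and $\zeta_1=\delta_1$. The endpoints of $J_t$ move with speed at most $2$, so $W_2(\zeta_s,\zeta_t)\le\sqrt{1+3\eta}\,|s-t|$. By \eqref{eq:avg}, $\sigma$ is a $\min\{L,2\}$-bicombing once $\eta$ is small enough.

Given a second pair $(\mu',\nu')$, let $(X,X')$ be an optimal coupling of $(\mu,\mu')$ on $\{I=0\}$ and of $(\nu,\nu')$ on $\{I=1\}$. Then $\Delta\le r$.

Suppose $r\le V/2$. Concatenate the curves $\tilde m^{\{I=i\}}$ as in \eqref{eq:c}, which is possible because both end at $m'_1$. The resulting curve $\tilde c$ joins $\mu$ to $\nu$. It is $2h$-linked to $c$, and it stays within $3\Delta$ of the curve $c'$ of the second pair. Each $J_t$ has $0$ or $1$ as an endpoint, and $c=\tilde c$ there. Lemma~\ref{lem:smear} and \eqref{eq:avg} give
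\[
W_2\bigl(\sigma_t(\mu,\nu),\sigma_t(\mu',\nu')\bigr)\le C_\eta\,r\sqrt{d\log(e/V)} .
\]
If $r>V/2$, the same distance is at most $2W_2(\mu,\nu)+r+2W_2(\mu',\nu')\le Cr$. Since $V=\frac12W_2(\mu,\nu)$, the two cases give the stated bound.
\end{proof}

\section{Optimality of the Modulus}\label{sec:lower}

Both lower bounds follow from one statement about finite chains of measures.

\begin{proposition}\label{prop:lower}
There is a universal $C_0>1$ with the following property. For every integer $D\geq1$ there are a finite graph $\mathsf H$, a number $R\geq C_0^{-D}$, and measures $\mu_v,\nu_v\in\cP([0,1]^3)$ indexed by the vertices of $\mathsf H$, such that:
\begin{enumerate}[{\rm(a)}]
\item $W_2(\mu_v,\nu_v)\le R$ for every $v$, and $W_2(\mu_v,\mu_{v'}),\,W_2(\nu_v,\nu_{v'})\le R\sqrt{2/D}$ for adjacent $v,v'$.
\item Let $0\le\theta<1$, $N\geq2$ and $D\geq D_0(\theta,N)$. Suppose that for every $v$ we are given measures $\mu_v=\rho_0^v,\rho_1^v,\dots,\rho_N^v=\nu_v$ in $\cP_2(\R^3)$ with
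\begin{equation}\label{eq:chain}
\sum_{i=0}^{N-1}W_2^2(\rho^v_i,\rho^v_{i+1})\le\theta R^2 .
\end{equation}
Then there are adjacent $v,v'$ and an index $i$ such that
\[
W_2(\rho_i^v,\rho_i^{v'})\geq\frac{1-\theta}{136\sqrt N}\,R .
\]
\end{enumerate}
\end{proposition}

Properties (a) and (b) are unchanged if all measures and $R$ are dilated by the same factor. We work in a large cube and rescale at the end.

\subsection{A network of atoms}

Marcus, Spielman and Srivastava~\cite{MSS15} show that every regular bipartite Ramanujan graph has a Ramanujan $2$-lift. Starting from $K_{3,3}$, we obtain a $3$-regular bipartite graph $\mathsf H$ with $n=6\cdot4^D$ vertices and second adjacency eigenvalue at most $2\sqrt2$. Consequently, every map $\Phi$ from its vertices to a Euclidean space, with mean $\overline\Phi$, satisfies
\begin{equation}\label{eq:poincare}
\frac1n\sum_v|\Phi(v)-\overline\Phi|^2\le\frac{3/2}{3-2\sqrt2}\max_{v\sim v'}|\Phi(v)-\Phi(v')|^2\le9\max_{v\sim v'}|\Phi(v)-\Phi(v')|^2 .
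\end{equation}

Let $\Gamma$ be the Cartesian product of $\mathsf H$ with the path $\{0,\dots,D\}$. It is bipartite and has $M=n(D+1)$ vertices. Label these by $1,\dots,M$. To the vertex $u$ with label $i$ attach a horizontal \emph{line}
\[
\ell_u:=\begin{cases}[0,M]\times\{i\}\times\{0\}&\text{if $u$ is in the first class},\\ \{i\}\times[0,M]\times\{1\}&\text{if $u$ is in the second class}.\end{cases}
\]
For each edge of $\Gamma$, join the two corresponding lines by the unique vertical unit segment that meets both, called a \emph{bridge}. Distinct lines are at distance at least $1$, and so are distinct bridges. A bridge is at distance at least $1$ from every line other than the two it joins.

Put $k=100D$ and $k'=2MkD$. Let $S$ consist of the points of the bridges with height in $k^{-1}\mathbb Z$, together with the points of the lines with free coordinate in $(k')^{-1}\mathbb Z$. Let $s_u\in\ell_u$ be the point with free coordinate $0$. With $Q=|S|+1$, define
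\[
\mu_v:=\frac1Q\Bigl(\delta_{s_{(v,0)}}+\sum_{s\in S}\delta_s\Bigr),\qquad
\nu_v:=\frac1Q\Bigl(\delta_{s_{(v,D)}}+\sum_{s\in S}\delta_s\Bigr),\qquad
R^2:=\frac{D+1}{kQ}.
\]

Consider a simple path in $\Gamma$ from $u$ to $u'$ with $l\le D$ edges. It gives a chain of distinct consecutive points of $S$ from $s_u$ to $s_{u'}$, which crosses $l$ bridges and runs along $l+1$ lines. The sum of its squared steps is at most
\[
\frac lk+\frac{(l+1)M}{k'}\le\frac{l+1}k .
\]
Moving one atom along each step of the chain transfers the extra atom from $s_u$ to $s_{u'}$. Taking $l=D$ and $l=1$ proves (a).

The numbers $M,k,Q$ are at most exponential in $D$. After dilation by $1/M$, the measures therefore lie in $[0,1]^3$ and $R\geq C_0^{-D}$. We continue with the undilated configuration.

\subsection{Locating the displaced mass}

Let $g(x)=\dist(x,S)$. For each vertex $u$ of $\Gamma$ define
\[
g_u(x):=\min\bigl\{g(x),\,(1-\dist(x,\ell_u))_+\bigr\},\qquad F_u(\rho):=\|g_u\|_{L^2(\rho)} .
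\]
Each $g_u$ is $1$-Lipschitz, and at most four of them are nonzero at any point. Hence $\sum_u|g_u(x)-g_u(x')|^2\le8|x-x'|^2$. Integrating against an optimal plan gives
\begin{equation}\label{eq:F}
\sum_u|F_u(\rho)-F_u(\rho')|^2\le8\,W_2^2(\rho,\rho').
\end{equation}
Also, $F_u(\rho)=0$ if $\rho$ is supported on $S$.

Let $\mathcal B_v$ be the closed ball of radius $D$ around $(v,0)$ in $\Gamma$. The next lemma says that a chain satisfying \eqref{eq:chain} must move mass away from $S$ near the lines of this ball.

\begin{lemma}\label{lem:local}
Put $a=(1-\theta)/4$ and assume $D\geq1/a$. Every chain from $\mu_v$ to $\nu_v$ satisfying \eqref{eq:chain} has
\[
\sum_{i=1}^{N-1}\sum_{u\in\mathcal B_v}F_u(\rho_i^v)^2\geq\frac{a^2R^2}4 .
\]
\end{lemma}

\begin{proof}
Define $\psi$ on the line $\ell_u$ by $\psi=k^{-1}\bigl(D-d_\Gamma((v,0),u)\bigr)_+$, and extend it affinely along the bridges. Then $0\le\psi\le1/100$, and
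\begin{equation}\label{eq:psi}
|\psi(s)-\psi(s')|\le|s-s'|^2\qquad(s,s'\in S).
\end{equation}
This is clear if $|s-s'|\geq1$ or if both points lie on the same line. In the remaining case, one point lies on a bridge, and the other lies on that bridge or on one of the two lines it joins. Their heights then differ by some $y\in k^{-1}\mathbb Z_{\geq0}$, and $|\psi(s)-\psi(s')|\le y/k\le y^2$.

Let $s(x)$ be a Borel choice of a nearest point of $S$. Set $\varphi(x)=\psi(s(x))$ if $g(x)\le1/10$, and $\varphi(x)=0$ otherwise. Put $w=\sum_{u\in\mathcal B_v}g_u^2$. We claim that
\begin{equation}\label{eq:phi}
\varphi(x)-\varphi(x')\le(1+a)|x-x'|^2+\frac4a\bigl(w(x)+w(x')\bigr)\qquad(x,x'\in\R^3).
\end{equation}
Since $0\le\varphi\le1/100$, we may assume that $\varphi(x)>0$ and $|x-x'|\le1/10$. Then both $x$ and $x'$ are within $1/5$ of $s(x)$, and $\psi(s(x))>0$.

A point of $S$ at which $\psi>0$ lies either on a line indexed by $\mathcal B_v$ or on a bridge between two such lines. It is therefore within $1/2$ of some $\ell_u$ with $u\in\mathcal B_v$. For this $u$, both $x$ and $x'$ are within $7/10$ of $\ell_u$, while $g\le1/5$ at both points. Thus $g_u=g$, and hence $w\geq g^2$, at $x$ and at $x'$.

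If $g(x')>1/10$, then $\varphi(x)\le1/100\le w(x')$, and \eqref{eq:phi} holds. Otherwise, \eqref{eq:psi} gives
\begin{align*}
\varphi(x)-\varphi(x')&\le\bigl(|x-x'|+g(x)+g(x')\bigr)^2\\
&\le(1+a)|x-x'|^2+2\Bigl(1+\frac1a\Bigr)\bigl(g(x)^2+g(x')^2\bigr),
\end{align*}
which again proves \eqref{eq:phi}.

Since $\varphi=\psi$ on $S$, we have
\[
\int\varphi\,\dd(\mu_v-\nu_v)=\frac D{kQ}\geq(1-a)R^2 .
\]
Integrate \eqref{eq:phi} against optimal plans between consecutive measures of the chain, and sum. As $w=0$ on $S$, this gives
\[
(1-a)R^2\le(1+a)\theta R^2+\frac8a\sum_{i=1}^{N-1}\int w\,\dd\rho_i^v .
\]
Finally, $(1+a)\theta=(1+a)(1-4a)\le1-3a$, and the lemma follows.
\end{proof}

\subsection{The expander argument}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
It remains to prove (b). Define
\[
\Phi(v):=\bigl(F_u(\rho^v_i)\bigr)_{u\in\Gamma,\ 1\le i<N},
\]
and let $\Pi_v$ be the orthogonal projection onto the coordinates with $u\in\mathcal B_v$. Lemma~\ref{lem:local} gives $|\Pi_v\Phi(v)|\geq aR/2$.

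By \eqref{eq:chain}, $W_2^2(\mu_v,\rho_i^v)\le NR^2$. So \eqref{eq:F} gives $|\Phi(v)|^2\le8N^2R^2$, and the mean $\overline\Phi$ satisfies the same bound. A fixed vertex of $\Gamma$ belongs to $\mathcal B_v$ for at most $3\cdot2^D$ values of $v$. Consequently, for $D\geq D_0(\theta,N)$,
\[
\frac1n\sum_v|\Pi_v\overline\Phi|^2\le\frac{3\cdot2^D}{n}\,|\overline\Phi|^2\le4\cdot2^{-D}N^2R^2\le\frac{a^2R^2}{16}.
\]
By the triangle inequality,
\[
\Bigl(\frac1n\sum_v|\Phi(v)-\overline\Phi|^2\Bigr)^{1/2}\geq\Bigl(\frac1n\sum_v\bigl|\Pi_v(\Phi(v)-\overline\Phi)\bigr|^2\Bigr)^{1/2}\geq\frac{aR}4 .
\]
By \eqref{eq:poincare}, some adjacent $v,v'$ satisfy $|\Phi(v)-\Phi(v')|\geq aR/12$. On the other hand, \eqref{eq:F} gives
\[
|\Phi(v)-\Phi(v')|^2\le8N\max_iW_2^2(\rho_i^v,\rho_i^{v'}).
\]
The maximal distance is thus at least $aR/(34\sqrt N)$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:geo}(ii) and~\ref{thm:bar}(ii)]
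The set $\Omega$ contains a three-dimensional cube of some side $c_\Omega>0$. Orthogonal projection onto the affine span of this cube does not increase $W_2$, and it fixes measures carried by the cube. Hence Proposition~\ref{prop:lower} applies to chains in $\cP(\Omega)$.

For small $r$, let $D$ be the largest integer with $c_\Omega C_0^{-D}\sqrt{2/D}\geq r$. Then $D\geq c\log(e/r)$, with $c$ universal, once $r$ is small in terms of $\Omega$. Dilate the configuration by a factor at most $c_\Omega$ so that $R\sqrt{2/D}=r$, and place it in the cube. Adjacent data are now within distance $r$, and $R\geq c\,\omega(r)$.

For an $L$-bicombing, take $N=\lceil2L^2\rceil$ and $\rho_i^v=\sigma_{i/N}(\mu_v,\nu_v)$. Then \eqref{eq:chain} holds with $\theta=1/2$, and so $\osc_\sigma(r)\geq cR/L$.

For an $\alpha$-barycenter map, take $N=2$ and $\rho_1^v=b(\PP_v)$, where $\PP_v=\frac12(\delta_{\mu_v}+\delta_{\nu_v})$. Since $V(\PP_v)\le R/2$, inequality \eqref{eq:chain} holds with $\theta=\alpha/2$. Adjacent vertices satisfy $\bW_2(\PP_v,\PP_{v'})\le r$, and so $\osc_b(r)\geq c(2-\alpha)R$.
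\end{proof}

\section{Applications}\label{sec:app}

\subsection{Retractions and bicombings}

A geodesic bicombing $\beta$ on a metric space $(\mathcal Y,\mathsf d)$ is \emph{conical} if
\[
\mathsf d\bigl(\beta_t(x,y),\beta_t(x',y')\bigr)\le(1-t)\,\mathsf d(x,x')+t\,\mathsf d(y,y').
\]
Normed spaces, $\mathrm{CAT}(0)$ spaces and injective metric spaces have conical bicombings~\cite{DL15}.

\begin{corollary}\label{cor:retract}
Let $d\geq3$.
\begin{enumerate}[{\rm(i)}]
\item If $\mathcal Y$ has a conical bicombing, there are no Lipschitz maps $\iota:\cP(\Omega)\to\mathcal Y$ and $\pi:\mathcal Y\to\cP(\Omega)$ with $\pi\circ\iota=\mathrm{id}$.
\item No map $b:\cP(\cP(\Omega))\to\cP(\Omega)$ with $b(\delta_\mu)=\mu$ for all $\mu$ is Lipschitz from $\bW_1$ to $W_2$.
\item Every $L$-bicombing of $(\cP_2(\R^d),W_2)$ has $\osc_\sigma(r)=\infty$ for all $r>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
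In case (i) take $\sigma_t(\mu,\nu)=\pi(\beta_t(\iota\mu,\iota\nu))$. In case (ii) take $\sigma_t(\mu,\nu)=b((1-t)\delta_\mu+t\delta_\nu)$. Either formula would define an $L$-bicombing, for some $L$, with $\osc_\sigma(r)\le Lr$. This contradicts Theorem~\ref{thm:geo}(ii).

For (iii), every dilation of the configuration in Proposition~\ref{prop:lower} is available. Choosing $R\sqrt{2/D}=r$ gives $\osc_\sigma(r)\geq cr\sqrt D/L$ for all large $D$.
\end{proof}

Part (ii) contrasts with the ground metric $W_1$, for which the mixture is a $1$-Lipschitz barycenter map; see, for example,~\cite{Kov26}.

\subsection{Estimation from samples}

Let $\PP=\sum_i\lambda_i\delta_{\rho_i}$ be finitely supported. Let $\hat\rho_i$ be the empirical measure of $n\geq2$ independent samples from $\rho_i$, and put $\widehat\PP_n=\sum_i\lambda_i\delta_{\hat\rho_i}$. Define $e_n$ to be $n^{-1/2}$ if $d<4$, $n^{-1/2}\log n$ if $d=4$, and $n^{-2/d}$ if $d>4$.

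\begin{corollary}
For arbitrary $\rho_i\in\cP(\Omega)$, the map of Theorem~\ref{thm:bar}(i) satisfies
\[
\E\,W_2^2\bigl(b(\widehat\PP_n),b(\PP)\bigr)\le C_{\alpha,d}\,e_n\log n .
\]
\end{corollary}

\begin{proof}
By~\cite[Theorem~1]{FG15}, $\E W_2^2(\hat\rho_i,\rho_i)\le C_de_n$. Hence $\E\bW_2^2(\widehat\PP_n,\PP)\le C_de_n$. The function $s\mapsto\omega(\sqrt s)^2$ is increasing and concave on $[0,1]$. The claim follows from Theorem~\ref{thm:bar}(i) and Jensen's inequality.
\end{proof}

The quantity estimated here is the approximate barycenter $b(\PP)$. For the exact barycenter, the corresponding bound in~\cite{CDM24} is of order $e_n^{1/6}$ and requires regular marginals.

\begin{appendices}
\section{Saddle points and a negative Sobolev estimate}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:saddle}]
\noindent\textbf{Step 1: Existence.}
Work in the canonical presentation. The $\Omega$-valued random variables and the admissible vectors form nonempty, bounded, closed, convex subsets of Hilbert spaces. On their product, $\cL$ is norm-continuous, concave in $Y$ and convex in $p$. These hypotheses imply the existence of a saddle point~\cite[Chapter~VI, Proposition~2.1]{ET76}. Let $Y_\PP,p_\PP$ be Borel representatives of one.

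\medskip
\noindent\textbf{Step 2: Other presentations.}
In any presentation, $(\rho_I,X)$ has the canonical law. The vector $p=p_\PP(\rho_I,X)$ is admissible, because
\[
\E[p_z\mid I]=\int p_{\PP,z}(\rho_I,x)\,\rho_I(\dd x)
\]
is almost surely constant.

Let $\hat Y$ and $\hat p$ be competitors, and let $\mathcal F=\sigma(\rho_I,X)$. Since $\Omega$ is convex, $\E[\hat Y\mid\mathcal F]$ is $\Omega$-valued. The vector $\E[\hat p\mid\mathcal F]$ is admissible for the canonical problem, because
\[
\E\bigl[\E[\hat p_z\mid\mathcal F]\bigm|\rho_I\bigr]=\E\bigl[\E[\hat p_z\mid I]\bigm|\rho_I\bigr]
\]
is constant. The integrand of $\cL$ is concave in $Y$ and convex in $p$, and $X,Y,p$ are $\mathcal F$-measurable. The conditional Jensen inequality and Step~1 give
\[
\cL(\hat Y,p)\le\cL\bigl(\E[\hat Y\mid\mathcal F],p\bigr)\le\cL(Y,p)\le\cL\bigl(Y,\E[\hat p\mid\mathcal F]\bigr)\le\cL(Y,\hat p).\qedhere
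\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:neg}]
By the Riesz representation theorem, there is $\xi\in L^2(\rho+\tilde\rho;\R^d)$, of norm at most $h$, such that
\[
\int\varphi\,\dd(\tilde\rho-\rho)=\int\langle\nabla\varphi,\xi\rangle\,\dd(\rho+\tilde\rho)\qquad\text{for all }\varphi\in C_c^\infty(\R^d).
\]
For $0<s<1$, the measure $\rho_s=(1-s)\rho+s\tilde\rho$ dominates $\min\{s,1-s\}(\rho+\tilde\rho)$. The curve $(\rho_s)$ therefore solves the continuity equation with velocity
\[
\xi_s=\xi\,\frac{\dd(\rho+\tilde\rho)}{\dd\rho_s},\qquad\|\xi_s\|_{L^2(\rho_s)}\le\frac h{\sqrt{\min\{s,1-s\}}}.
\]
The metric speed of a solution is bounded by the $L^2$ norm of its velocity whenever that norm is integrable in time~\cite[Theorem~8.3.1]{AGS08}. Integrating over $s$ gives $W_2(\rho,\tilde\rho)\le2\sqrt2\,h$.
\end{proof}
\end{appendices}

\end{document}
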